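# Polylogarithmic Space and Near-Optimal Regret in Adversarial Bandits via Regret-Based Pruning

Claude

*Autonomous unpublished manuscript*

## Abstract

*Exp3* is the standard algorithm for the adversarial multi-armed bandit problem. With $n$ arms and $T$ rounds it attains the optimal regret $\sqrt{nT}$ up to a logarithmic factor, but it stores a weight for every arm. With polylogarithmic space, the best regret bound known to us is $\tilde O(nT^{2/3})$. We introduce *Guarded RBP*, which, like *Regret-Based Pruning* (RBP) in game solving, prunes actions by their regret. We prove that against any oblivious adversary it has regret $\tilde O(\sqrt{nT})$ with high probability, using polylogarithmic space and polylogarithmic time per round. The bound holds on every interval of rounds, which also gives near-optimal regret against a changing best arm.

## 1 Introduction

The adversarial multi-armed bandit problem models repeated decisions in which only the outcome of the chosen action is observed, as in routing, pricing, and advertising. The goal is low *regret*: the learner should lose little more than the best single arm in hindsight. With $n$ arms and $T\ge n$ rounds, the optimal regret is $\Theta(\sqrt{nT})$ [1, 2].

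The algorithms that attain this rate keep a statistic for each arm, so space becomes an obstacle when arms are numerous. For stochastic losses, a constant number of words suffices for nearly optimal regret [10]. Adversarial losses are harder, because an arm that was rightly forgotten may later become the best.

With *full information*, where all losses are revealed, the question of space is settled. Srinivas et al. [14] proved a lower bound, Peng and Zhang [13] obtained sublinear regret in sublinear space, and Peng and Rubinstein [12] obtained regret $\tilde O(\sqrt{nT})$ in polylogarithmic space.

With bandit feedback, Xu and Zhao [15] obtained sublinear regret in sublinear space. Braverman et al. [3] reached polylogarithmic space. Their regret is $\tilde O(\sqrt{nT})$ when *two* arms can be observed per round, and $\tilde O(nT^{2/3})$ in the bandit problem itself. They obtain the optimal rate with one observation when the best arm's losses arrive in random order. To our knowledge, it has remained open whether that rate is possible in small space for arbitrary losses.

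We show that it is. We save space by pruning, as does *Total RBP*, which Brown and Sandholm [5] developed for solving imperfect-information games. Total RBP judges an action by near-best play in the branch below it. If even that play yields no regret, the branch is pruned and all of its data is discarded.

Our algorithm, *Guarded RBP*, places each sampled arm in a loosely analogous branch. The branch offers a choice between the arm and a fallback strategy. Near-best play in the branch is almost as good as the arm, which makes pruning by its value sound. It is also almost as good as the fallback, which makes the branch cheap to observe.

The second property removes the $T^{2/3}$ barrier. Exploring on a fraction $\phi$ of the rounds yields a strategy with regret about $\sqrt{nT/\phi}$. If exploration costs $\phi T$, the best balance is of order $T^{2/3}$. In Guarded RBP, exploration costs about $\phi$ times the regret of the fallback. We learn the fallback in the same way on a fraction $\phi/4$ of the rounds, so this cost is only about $\sqrt{\phi nT}$.

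The guarantee requires an oblivious adversary, and this restriction is necessary. Against an adversary who reacts to the learner's choices, sublinear regret needs roughly $\sqrt n$ space even with full information [12].

## 2 Background

Before play begins, an adversary fixes a loss $\ell^t_i\in[0,1]$ for each arm $i\in\{1,\dots,n\}$ and round $t\in\{1,\dots,T\}$, where $n,T\ge2$. On round $t$ the learner picks one arm. It incurs that arm's loss, denoted $X^t$, and observes nothing else. The learner knows $n$ and $T$ and can draw fresh random bits. Every bit it keeps, random or not, counts as space.

*Time* $t$ is the moment after round $t$, and the interval $(s,t]$ consists of rounds $s+1,\dots,t$. For any sequence $f^t$ and interval $I$, write $f(I)=\sum_{t\in I}f^t$. The *regret* to arm $i$ on $I$ is $X(I)-\ell_i(I)$. The notation $\tilde O$ hides powers of $\log(nT)$.

By duplicating arms and appending rounds of zero loss, we assume that $n$ and $T$ are powers of two. We round losses down to multiples of $1/T$, which changes any regret by at most $1$. Define
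$$m=\log_2T,\qquad \lambda=10m,\qquad W=T/n.$$
A *block* is an interval $(s,s+L]\subseteq(0,T]$ in which $L$ is a power of two dividing $s$. For $t\ge1$, $\mathrm{low}(t)$ is the largest power of two dividing $t$.

### 2.1 Exponential Weights

We use a finite-precision form of the fixed-share algorithm of Herbster and Warmuth [8]. It keeps a distribution $\pi^t$ over a nonempty set of at most $T$ items. Items may enter or leave between rounds. Every probability is a positive multiple of $T^{-3}$.

On round $t$, each item $x$ receives a *charge* $z^t_x\in[0,2]$. Let $Z^t=\sum_x\pi^t(x)e^{-z^t_x}$. The next distribution must satisfy
$$\pi^{t+1}(x)\ \ge\ \Big(1-\frac1T\Big)\frac{\pi^t(x)e^{-z^t_x}}{Z^t}\tag{1}$$
for each item that stays.

To compute such a distribution, regard the right side as zero for new items. Give each item a multiple of $T^{-3}$ that exceeds the right side by between $T^{-3}$ and $3T^{-3}$. For $T\ge4$ these numbers sum to at most $1$. Give the remainder to any item.

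### 2.2 Regret-Based Pruning and Expert Pools

RBP [4] temporarily skips the branch of a game tree below an action with negative regret. Total RBP [5] replaces the action's record by the value of a near-best response in that branch. The branch can then be deleted, and rebuilt later from the opponent's average strategy.

A bandit learner has no such summary of its opponent, so deleted arms must be found again by sampling. For this we adapt the pool technique of Peng and Rubinstein [12]. They review sampled experts at geometrically spaced times. An expert is evicted if switching among a random subset of the pool would have matched it. An expert that never joins such a subset cannot affect the others. Our pruning test and the multiscale argument behind Theorem 1 follow their approach.

Combining each expert with an earlier algorithm is an idea of Peng and Zhang [13], who used it to shrink the range of the losses. What is new here is its use to pay for bandit exploration, together with the observation rates and layers that make the total cost $\tilde O(\sqrt{nT})$. The appendix proves everything that the upper bounds need.

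## 3 *Guarded RBP*: Regret-Based Pruning under Bandit Feedback

Let $M$ be the power of two in $[256m^4,512m^4)$. If $W<8M$, the learner always plays arm $1$. Its regret is then at most $T\le\sqrt{8MnT}$, which is within our bound. From now on assume $W\ge8M$.

**Layers.** Define
$$h_k=W/2^k,\qquad \phi_k=MW/h_k^2,$$
and let $K$ be the largest $k$ with $\phi_k\le1/2$. Then $1\le K\le m$, and
$$2MW\le h_K^2<8MW,\qquad \sum_{k=1}^K\phi_k<1.\tag{2}$$

On each round, layer $k$ recommends a distribution $\sigma^t_k$ over arms. Its expected loss is $v^t_k=\sum_i\sigma^t_k(i)\ell^t_i$. Layer $0$ always recommends arm $1$. All layers run concurrently. We now describe layer $k\ge1$, writing $h=h_k$.

**Branches.** For every block $(s,s+L]$ with $h\le L\le W$, the layer creates $10m$ branches at time $s$. Each branch $x$ has birth time $s_x=s$ and an independent, uniformly random arm $i_x$. It has two *options*: play $i_x$, or play an arm drawn from the fallback $\sigma^t_{k-1}$.

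The first *checkpoint* of these branches is $s+L$. After a checkpoint $t<T$, the next is $t+\mathrm{low}(t)$. The value of $\mathrm{low}$ at least doubles from one checkpoint to the next, so there are at most $m$ checkpoints. A branch is *live* until it is deleted, which can happen only at a checkpoint.

The checkpoints cut the life of a branch into blocks called *legs*. We cut each leg longer than $W$ into blocks of length $W$, and call the resulting pieces and the uncut legs *stints*. Let $L^t_x\in[h,W]$ be the length of the stint containing round $t$. The legs after the first have distinct lengths, so at most $m$ stints are shorter than $W$. Hence every interval $J$ in the life of $x$ satisfies
$$\sum_{t\in J}\frac1{L^t_x}\le m+\frac{|J|}{W}.\tag{3}$$

**Play.** Each round is assigned to at most one layer, with probability $\phi_k$ for layer $k$. On an unassigned round the learner plays from $\sigma^t_K$.

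On its own rounds, layer $k$ *probes* at most one live branch. Given the past, the overall probability that $x$ is probed on round $t$ is
$$p^t_x=L^t_x/h^2.$$
The layer never has more than $M$ live branches (Theorem 2), so these probabilities sum to at most $\phi_k$. If the layer probes no branch, it plays from $\sigma^t_{k-1}$. Observations from rounds without a probe are ignored.

A probed branch draws an option from its distribution $w^t_x$ and plays it. The *estimated loss* of a live branch is
$$Y^t_x=\frac{X^t\,\mathbf 1\{x\text{ is probed}\}}{p^t_x}\in[0,h].$$

**Updates.** The distribution $w_x$ is reset to uniform at the start of each stint. Within the stint it follows (1), with the implicit-exploration charges [9, 11]
$$z^t_o=\frac{X^t\,\mathbf 1\{x\text{ is probed and draws option }o\}}{h\,p^t_x\,w^t_x(o)+1}.\tag{4}$$

The layer also keeps a distribution $\pi^t$ over its live branches. It follows (1), with charges
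$$z^t_x=\frac{Y^t_x}{h}+\frac1{L^t_x}.\tag{5}$$
The second term offsets the variance of rarely probed branches, in the manner of second-order corrections [6]. The recommendation $\sigma^t_k$ is to draw $x$ from $\pi^t$, draw an option from $w^t_x$, and follow that option.

**Pruning.** Let $Q_t$ be the set of live branches of the layer that have a checkpoint at time $t$. For $F\subseteq Q_t$, a *relay* for $(s,t]$ through $F$ is a partition of $(s,t]$ into at most three intervals, each assigned to a member of $F$ that was live throughout it. The dividing points must be birth times of members of $F$. The estimated loss of a relay is the sum of the estimated losses of its branches on their intervals. Let $V(F,s,t)$ be the least estimated loss of a relay, or $+\infty$ if there is none.

Let $q$ be the power of two in $(\frac1{4m},\frac1{2m}]$. At time $t$, each member of $Q_t$ independently joins a *panel* $F_t$ with probability $q$. We then simultaneously prune every $x\in Q_t$ for which
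$$V(F_t\setminus\{x\},s_x,t)-Y_x\big((s_x,t]\big)\ \le\ h.\tag{6}$$
The left side is the regret of the best relay for not having followed $x$. All data of a pruned branch is discarded. If more than $240m^3$ members of $Q_t$ remain, we say that an *overflow* occurs, and keep only the $240m^3$ oldest, breaking ties in a fixed order. The branches born at time $t$ are created afterward.

Theorem 1 shows that this pruning is sound: every layer recommends a strategy whose regret is proportional to its own tolerance $h_k$.

**Theorem 1.** *With probability at least $1-5T^{-2}$, every layer $k\in\{0,\dots,K\}$, interval $I$, and arm $i$ satisfy*
$$v_k(I)-\ell_i(I)=O(m^3nh_k).$$

The proof asks what would happen to a branch for arm $i$ created at a given block. If it could be pruned, then other branches nearly match arm $i$ for a while. Otherwise the block is an opportunity to find arm $i$ and keep it. With high probability only $O(n)$ opportunities are missed, and each adds $\tilde O(h_k)$ to the regret.

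### 3.1 Guarded RBP Requires Polylogarithmic Space

A panel member escapes (6) only if its advantage over the older members is not matched by the combined advantages of two younger members. There are only $m$ scales of advantage, so only $O(m)$ panel members escape. Since the panel is a random sample, few branches outside it escape either. Theorem 2 states the resulting bounds.

**Theorem 2.** *On every run, each layer has at most $M$ live branches on any round, and Guarded RBP uses $O(\log^{10}T)$ bits of space and $\mathrm{polylog}(T)$ time per round. With probability at least $1-T^{-2}$, no overflow occurs.*

### 3.2 Guarded RBP Has a Near-Optimal Regret Bound

Theorem 1 concerns recommendations, while the learner also pays for its probes. On the rounds of layer $k$, the learner does nearly as well as layer $k-1$. That layer has regret $\tilde O(nh_k)$, and these rounds have probability $\phi_k$. Their cost is therefore $\tilde O(T/h_k)$. The sum over layers is dominated by the last one, where $h_K$ is $\sqrt{T/n}$ up to logarithmic factors.

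**Theorem 3.** *Against any oblivious adversary, with probability at least $1-1/T$, Guarded RBP satisfies*
$$X(I)-\ell_i(I)=O\big(\sqrt{nT}\,\log^5T\big)$$
*simultaneously for all arms $i$ and intervals $I\subseteq(0,T]$. The same bound holds for the expected maximum of the left side.*

Because Theorem 3 covers every interval, it also lets the learner follow a best arm that changes over time.

**Corollary 1.** *Let $1\le S\le T/n$, and restart Guarded RBP every $\lceil T/S\rceil$ rounds. Its expected regret to the best sequence of arms with at most $S$ constant pieces is $O(\sqrt{nST}\log^5T)$, and it uses $O(\log^{10}T)$ bits.*

## 4 Comparison with Earlier Bounds

The table lists guarantees against an oblivious adversary, up to logarithmic factors.

| Algorithm | Losses observed per round | Space | Regret |
|---|---|---|---|
| Exp3 [2] | one | $n$ | $\sqrt{nT}$ |
| Peng and Rubinstein [12] | full information | polylog | $\sqrt{nT}$ |
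| Braverman et al. [3] | two | polylog | $\sqrt{nT}$ |
| Braverman et al. [3] | one | polylog | $nT^{2/3}$ |
| **Guarded RBP** | **one** | **polylog** | $\sqrt{nT}$ |

For $T\ge n$, every bandit algorithm has expected regret $\Omega(\sqrt{nT})$ on some fixed loss sequence, whatever its space [2]. Concatenating $S$ independent hard instances gives $\Omega(\sqrt{nST})$ in the setting of Corollary 1. Both of our regret bounds are therefore optimal up to logarithmic factors.

This comparison is asymptotic. We have not run experiments, and the constants and logarithmic factors in our analysis are large.

## 5 Conclusions

Guarded RBP attains the minimax regret of adversarial bandits, up to logarithmic factors, in polylogarithmic space. It evaluates each arm through near-best play in a branch that also contains a fallback. This makes arms both safe to forget and cheap to examine. It remains open whether regret $O(\sqrt{nT})$, with no logarithmic factor, is possible in polylogarithmic space.

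# Appendix

Each lemma below precedes the first proof that needs it. We write $\mathbb E_t$ for expectation given everything before round $t$. The union bounds use $e^{-\lambda}\le T^{-10}$ and three counts: there are at most $T^2$ intervals, fewer than $T$ blocks of length at least $2$, and at most $10m^2T\le T^2$ branches in total.

## A Lemma 1

Lemma 1 is the usual guarantee of fixed share.

**Lemma 1.** *Under (1), if item $x$ is present throughout an interval $J$, then $-\sum_{t\in J}\ln Z^t\le z_x(J)+\lambda$.*

*Proof.* Let $J=(s,u]$. We have $\pi^{s+1}(x)\ge T^{-3}$ and $\pi^u(x)e^{-z^u_x}/Z^u\le1$. Applying (1) on the rounds in between gives
$$1\ge T^{-3}(1-1/T)^{T-1}e^{-z_x(J)}\Big/\prod_{t\in J}Z^t.$$
Take logarithms, and use $(1-1/T)^{T-1}\ge1/e$ and $3\ln T+1\le\lambda$. ∎

## B Lemma 2

Lemma 2 shows that a branch plays a near-best response: its estimated loss is not much greater than the loss of either option. The calculation follows Neu [11].

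**Lemma 2.** *With probability at least $1-T^{-2}$, the following holds for every layer $k\ge1$, branch $x$ of that layer, and interval $J$ inside a stint on which $x$ is live:*
$$Y_x(J)\le\min\{\ell_{i_x}(J),\,v_{k-1}(J)\}+6\lambda h_k.$$

*Proof.* Fix $x$ and $J$. Whether $x$ is live on the stint is determined before $J$ begins. Let $h=h_k$, let $L$ be the length of the stint, and put $p=L/h^2$ and $\kappa=hp=L/h\ge1$. Let $c^t_o$ be the expected loss of option $o$, which is $\ell^t_{i_x}$ or $v^t_{k-1}$.

Suppose $x$ is probed on round $t$ and draws $o$. Write $w=w^t_x(o)$. Since $X^t\le1$ and $u/(1+u)\le\ln(1+u)$,
$$z^t_o=\frac{X^t}{\kappa w+1}\le\ln\Big(1+\frac{X^t}{\kappa w}\Big).$$
This event has probability $pw$, and otherwise $z^t_o=0$. So $\mathbb E_te^{z^t_o}\le1+c^t_o/h\le e^{c^t_o/h}$. Therefore $\exp(z_o(J)-c_o(J)/h)$ has expectation at most $1$. By Markov's inequality, except with probability $e^{-\lambda}$,
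$$z_o(J)\le c_o(J)/h+\lambda\le\kappa+\lambda.\tag{7}$$
A union bound gives (7) for all $x$, $J$, and $o$, except with probability $2T^4e^{-\lambda}\le T^{-2}$.

On a round when $x$ is probed and draws $o$, we have $wz^t_o=(X^t-z^t_o)/\kappa\le1/\kappa$ and $X^t/\kappa=Y^t_x/h$. Thus the normalizer of the branch's own update satisfies
$$-\ln Z^t\ \ge\ 1-Z^t\ \ge\ w\Big(z^t_o-\frac{(z^t_o)^2}2\Big)\ \ge\ \frac{Y^t_x}h-\frac3{2\kappa}\sum_{o'}z^t_{o'}.$$
On all other rounds, the first and last expressions are both zero. Sum over $J$, and apply Lemma 1 and (7). For either option $o$,
$$\frac{Y_x(J)}h\le\frac{c_o(J)}h+2\lambda+\frac{3(\kappa+\lambda)}\kappa\le\frac{c_o(J)}h+6\lambda.\qquad∎$$

## C Lemma 3

Lemma 3 bounds the true loss of a layer's recommendation by the estimated loss of any sequence of its branches. The sequence may be chosen in hindsight.

**Lemma 3.** *With probability at least $1-T^{-2}$, the following holds for every layer $k\ge1$ and interval $I$. If $I$ is partitioned into intervals $J_1,\dots,J_r$, and $x_j$ is a branch of the layer that is live throughout $J_j$, then*
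$$v_k(I)\le\sum_{j=1}^rY_{x_j}(J_j)+h_k(n+3\lambda r).$$

*Proof.* Let $h=h_k\ge2$. Let $c^t_x\in[0,1]$ be the expected loss of following branch $x$ on round $t$. Then
$$\mathbb E_tY^t_x=c^t_x,\qquad \mathbb E_t(Y^t_x)^2\le h^2/L^t_x,\qquad v^t_k=\sum_x\pi^t(x)c^t_x.$$
Using $e^{-u}\le1-u+u^2/2$ for $u\ge0$, and then $c^t_x/h\le1/2$, we get
$$\mathbb E_te^{-Y^t_x/h}\le1-\frac{c^t_x}h+\frac1{2L^t_x}\le\Big(1-\frac{c^t_x}h\Big)e^{1/L^t_x}.$$
By (5), the normalizer of the layer's update therefore satisfies $\mathbb E_tZ^t\le1-v^t_k/h\le e^{-v^t_k/h}$. So $\prod_{t\in I}Z^te^{v^t_k/h}$ has expectation at most $1$. Except with probability $mT^2e^{-\lambda}\le T^{-2}$, all $k$ and $I$ satisfy
$$v_k(I)\le-h\sum_{t\in I}\ln Z^t+\lambda h.$$
By Lemma 1 and (3), the rounds of $J_j$ contribute at most $Y_{x_j}(J_j)+h(m+|J_j|/W+\lambda)$ to the right side. Sum over $j$ and use $|I|/W\le n$. ∎

## D Lemma 4

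Lemma 4 shows that the test (6) alone keeps the pool small. Its second step is the sampling identity of Gärtner and Welzl [7].

**Lemma 4.** *With probability at least $1-T^{-2}$, no overflow occurs.*

*Proof.* Fix a layer and a time $t$, and condition on everything before the panel is drawn. For $F\subseteq Q_t$, let $U(F)$ be the set of members of $Q_t$ that escape (6) when the panel is $F$. Enlarging $F$ can only shrink $U(F)$.

We first show that $|U(F)\cap F|\le2m+1$ for every $F$. Order $F$ by birth time, breaking ties arbitrarily. For each member $x$ other than the first, define its *advantage*
$$g(x)=\min_{a\in F,\ a\text{ before }x}Y_a\big((s_x,t]\big)-Y_x\big((s_x,t]\big)\le hT.$$
If $g(x)\le h$, then $x$ is pruned by a relay with one interval. Otherwise $g(x)$ lies in one of the $m$ ranges $(2^jh,2^{j+1}h]$, where $0\le j<m$.

Suppose $x,y,u$ occur in this order and their advantages lie in the same range. Let $a$ attain the minimum for $x$. Consider the relay that follows $a$ on $(s_x,s_y]$, then $y$ on $(s_y,s_u]$, then $u$ on $(s_u,t]$, omitting empty intervals. Its estimated loss is
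$$Y_a\big((s_x,t]\big)-(Y_a-Y_y)\big((s_y,t]\big)-(Y_y-Y_u)\big((s_u,t]\big).$$
This is at most $Y_x((s_x,t])+g(x)-g(y)-g(u)\le Y_x((s_x,t])$, so $x$ is pruned. Thus only the first member of $F$ and the last two members of each range can escape.

Now let $F'$ contain each member of $Q_t$ independently with probability $q'=q/(10m)$. The event $x\in U(F')$ depends only on $F'\setminus\{x\}$. Hence
$$q'\,\mathbb E|U(F')|=\mathbb E|U(F')\cap F'|\le3m.$$
So $\mathbb E|U(F')|\le120m^3$, and $|U(F')|\le240m^3$ with probability at least $1/2$.

The actual panel can be coupled to contain $10m$ independent copies of $F'$, because $1-(1-q')^{10m}\le q$. An overflow at time $t$ therefore has probability at most $2^{-10m}=T^{-10}$. There are at most $mT$ pairs of a layer and a time. ∎

## E Proof of Theorem 1

*Proof.* Layer $0$ has regret at most $T=nh_0$. Every interval is a disjoint union of at most $2m$ blocks. It therefore suffices to prove a bound of $O(m^2nh)$ for each layer $k\ge1$, arm $i$, and block $I=(\alpha,\beta]$, where $h=h_k$. This is immediate if $|I|<h$, so assume $|I|\ge h$.

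**Silent branches.** For the analysis, draw in advance the arm of every branch and its panel coins, of which there are at most $m$. Call a branch *silent* if none of its coins would place it on a panel. Branches are silent independently, each with probability at least $1-mq\ge1/2$. By Hoeffding's inequality, a block has fewer than $m$ silent branches with probability at most $e^{-3.2m}\le T^{-4}$. So, except with probability $T^{-2}$, every block at which any layer creates branches has at least $m$ silent ones.

Define the *shadow run* for layer $k$ to consist of layers $0,\dots,k-1$ and the non-silent branches of layer $k$. These are probed, updated, and pruned by the same rules as before. The distribution $\pi$ of layer $k$ plays no part in it. Given all the coins and arms, the law of the shadow run does not depend on the arms of the silent branches of layer $k$. This uses the fact that the losses are fixed in advance. Consequently:

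$(\ast)$ *Given the coins and the entire shadow run, the arms of the silent branches of layer $k$ are independent and uniform.*

We couple the shadow run with the real run so that they agree on their common branches until the real layer $k$ first overflows. Suppose they agree before round $t$. The common branches are affected only by which of them is probed, if any, and by the option and arm that it draws. The probabilities of these outcomes depend only on the common state, so we use the same outcome in both runs. If no common branch is probed, the real run draws the rest of its outcome from the appropriate conditional law. Panels contain no silent branches, so (6) makes the same decisions about common branches in both runs. This maintains the agreement. After an overflow, the runs continue separately.

**Promising blocks.** Define
$$\mu(u)=6\lambda h\,(m+u/W).$$
By (3), a branch $x$ completes at most $m+(t-s_x)/W$ stints up to a checkpoint $t$. So on the event of Lemma 2, every checkpoint $t$ that $x$ reaches satisfies
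$$Y_x\big((s_x,t]\big)\le\ell_{i_x}\big((s_x,t]\big)+\mu(t-s_x).\tag{8}$$

Consider a block $J=(s,s+L]\subseteq I$ with $h\le L\le W$. Its sequence of checkpoints includes $\beta$, because $\alpha<t<\beta$ implies $t+\mathrm{low}(t)\le\beta$. Call $J$ *promising* if, in the shadow run, every checkpoint $t\le\beta$ of $J$ satisfies
$$V(F_t,s,t)>\ell_i\big((s,t]\big)+\mu(t-s)+h.\tag{9}$$

Call a promising block a *hit* if one of its silent branches has arm $i$. Suppose (8) holds and there is no overflow. By (8) and (9), that branch escapes (6) at each checkpoint up to $\beta$. It is therefore live throughout $(s,\beta]$.

**A walk through $I$.** Let $L^*=\min\{W,|I|\}$, and start at the block $(\alpha,\alpha+L^*]$. From the current block $J=(s,s+L]$, proceed as follows.

1. If $J$ is not promising, *advance* to its first checkpoint $t\le\beta$ that violates (9).
2. If $J$ is promising and $L>h$, *split* it: the next block is its left half.
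3. If $J$ is promising and $L=h$, advance to $t=s+h$.

After advancing to $t$, stop if $t=\beta$. Otherwise the next block starts at $t$ and has length $\min\{\mathrm{low}(t),L^*\}$. The visited blocks are distinct, lie in $I$, and have lengths between $h$ and $L^*$. The walk is determined by the shadow run.

We claim that every block of length at most $L^*$ that properly contains the current block has already been visited and split. This is vacuous when the current block has length $L^*$, and a split preserves it. It remains to consider an advance from $J$ to $t$ with $\mathrm{low}(t)<L^*$.

Every checkpoint $t$ of $J$ satisfies $t-\mathrm{low}(t)\le s$. Indeed, this holds at the first checkpoint, and $t-\mathrm{low}(t)$ does not increase from one checkpoint to the next. The smallest block that properly contains the new block is $(t-\mathrm{low}(t),\,t+\mathrm{low}(t)]$, and it therefore properly contains $J$ too. The claim follows by induction.

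Thus each visited block either has length $L^*$ or is half of a block that was split earlier. There are at most $n$ blocks of the first kind.

Cut the walk off at its first hit, if it has one. Condition on the coins and the shadow run, and suppose every block has at least $m$ silent branches. By $(\ast)$, the probability that the walk passes $5n$ promising blocks without a hit is at most $(1-1/n)^{5nm}\le T^{-5}$. There are at most $mnT\le T^3$ choices of $(k,i,I)$. So, except with further probability $T^{-2}$, every shortened walk makes at most $5n$ splits and visits at most $11n$ blocks.

**The comparison sequence.** Assume the events of Lemmas 2, 3, and 4 and the two events above. Together they fail with probability at most $5T^{-2}$. The shortened walk partitions $I$ into at most $11n$ pieces. We cover each piece by branches that are live in the real run.

- For an advance of type 1, use a relay that witnesses the violation of (9).
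- For an advance of type 3, use any branch created for that block. By Lemma 2 its estimated loss there is at most $h+6\lambda h$.
- For a hit starting at $s$, use its silent branch with arm $i$ on $(s,\beta]$, and apply (8).

In each case, the piece $P$ is covered by at most three intervals whose total estimated loss is at most $\ell_i(P)+\mu(|P|)+h$. Lemma 3, with $r\le33n$, now gives
$$v_k(I)-\ell_i(I)\le11n(6\lambda hm+h)+6\lambda hn+h(n+99\lambda n)=O(m^2nh).\qquad∎$$

## F Proof of Theorem 2

*Proof.* On a given round, each live branch is on a leg containing that round. At most $m$ blocks can be such a leg. A block $(s,s+L]$ carries at most $10m$ new branches. If $L=\mathrm{low}(s)$, it also carries the at most $240m^3$ branches kept at time $s$. So a layer has at most $m(10m+240m^3)\le M$ live branches.

A branch stores its arm, birth time, schedule, weights, and total estimated loss. For each pair of live branches $x,y$ in a layer with $s_x\le s_y$, we also store $Y_x((s_x,s_y])$, recorded when $y$ is born. Every quantity in (6) is computed from differences of these numbers and the current totals.

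Each $Y^t_x$ is a multiple of $1/T$, because $1/p^t_x$ is an integer. Totals are at most $T^2$, weights are multiples of $T^{-3}$, and $n\le T$. So each stored number takes $O(m)$ bits, and the total is $O(KM^2m)=O(m^{10})$ bits.

Every probability used is a dyadic rational with $O(m)$ bits, so it can be sampled exactly. Drawing from $\sigma^t_k$ takes at most $k$ recursive steps. The updates (1) need only $O(m)$ bits of precision. Finally, (6) can be tested by enumerating polynomially many relays in $M$, one at a time. Thus the time per round is polynomial in $m$, and the working space fits in the stated bound.

The claim about overflow is Lemma 4. ∎

## G Proof of Theorem 3

*Proof.* Let $\bar\phi=1-\sum_{k=1}^K\phi_k$. Let $P^t_k=\sum_xp^t_x$, where the sum is over the live branches of layer $k$. We divide the learner's loss according to whether a probe takes place.

The quantity $X^t\mathbf 1\{\text{no probe}\}$ lies in $[0,1]$ and has conditional mean
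$$\bar\phi\,v^t_K+\sum_{k=1}^K(\phi_k-P^t_k)\,v^t_{k-1}.$$
By the Azuma–Hoeffding inequality, except with probability $T^{-2}$, its sum over every interval exceeds the sum of these means by at most $\sqrt{\lambda T}$.

The loss incurred by probing $x$ on round $t$ is exactly $p^t_xY^t_x$. On a stint of length $L$ in layer $k$, the rate $p^t_x=L/h_k^2$ is constant. Apply Lemma 2 to the intersection $J$ of the stint with $I$, and multiply by this rate. The probes of $x$ during $J$ lose at most
$$\sum_{t\in J}p^t_x\,v^t_{k-1}+6\lambda L/h_k.$$
By Theorem 2, the stints of live branches in one layer have total length at most $MT$. Hence the probes of layer $k$ during $I$ lose at most $\sum_{t\in I}P^t_kv^t_{k-1}+6\lambda MT/h_k$.

When the two parts are added, the terms containing $P^t_k$ cancel. This leaves
$$X(I)-\ell_i(I)\le\bar\phi\big(v_K(I)-\ell_i(I)\big)+\sum_{k=1}^K\phi_k\big(v_{k-1}(I)-\ell_i(I)\big)+\sum_{k=1}^K\frac{6\lambda MT}{h_k}+\sqrt{\lambda T}.$$

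Apply Theorem 1, and use $\phi_k\,nh_{k-1}=2MT/h_k$ and $\sum_k1/h_k\le2/h_K$. The right side is
$$O\Big(m^3nh_K+\frac{m^3MT}{h_K}+\sqrt{mT}\Big).$$
By (2), $h_K=\Theta(\sqrt{MT/n})$. The bound is therefore $O(m^3\sqrt{MnT})=O(m^5\sqrt{nT})$.

The total failure probability is at most $7T^{-2}\le1/T$. Regret never exceeds $T$, so failure adds at most $1$ to the expectation. ∎

## H Proof of Corollary 1

*Proof.* Let $\tau=\lceil T/S\rceil$. Fix a best sequence of arms with at most $S$ constant pieces. It depends only on the losses. Its changes and the restarts divide the rounds into at most $2S$ intervals, each lying within one run and having one comparison arm. By Theorem 3, the expected regret on each is $O(\sqrt{n\tau}\log^5T)$. The sum is $O(\sqrt{nST}\log^5T)$. Only the current run and a round counter are stored, so Theorem 2 gives the space bound. ∎
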